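\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sL}{\mathsf L}
\newcommand{\sU}{\mathsf U}

\title{The log-normal tail of the growth factor\\ in Gaussian elimination with partial pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how likely it is that elimination with partial pivoting has a large growth factor $\rho_n$ on an $n\times n$ standard Gaussian matrix. We prove that $\ln\PP(\rho_n>x)\sim-\ln^2x/(2\ln2)$ whenever $x$ is superpolynomial in $n$ and at most $(2-\delta)^n$. The upper bound takes effect already at $n^{1/2+o(1)}$. For each $\alpha>1/2$ we obtain $\PP(\rho_n>n^\alpha)=\exp(-\Theta(\ln^2n))$, which is the sharp form of a conjecture of Trefethen.
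\end{abstract}

\section{Introduction}

Explaining why Gaussian elimination with partial pivoting is stable in practice is a long-standing problem of numerical analysis. Wilkinson \cite{Wil} bounded the backward error of the algorithm in terms of the \emph{growth factor} $\rho_n$, which compares the largest entry met during the elimination with the largest entry of the input. In dimension $n$ it can reach $2^{n-1}$, yet such values are almost never observed. A natural way to quantify this is to take a matrix of independent standard normal entries and to ask for the tail of $\rho_n$.

The experiments of Trefethen and Schreiber \cite{TS} showed slow typical growth. Those in \cite[Lecture 22]{TB} suggest a size of order $\sqrt n$ and a tail that looks exponential. Trefethen conjectured \cite{TB,Tre} that for all $\alpha>1/2$ and $M>0$,
\begin{equation}\label{conj}
\PP(\rho_n>n^\alpha)\le n^{-M}\qquad\text{for all large }n.
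\end{equation}
Sankar \cite{San} obtained a bound $n^{O(\ln n)}$ on the growth in the more general smoothed setting. Huang and Tikhomirov \cite{HT} proved \eqref{conj} when $\alpha$ is sufficiently large in terms of $M$. We also recall a recent announcement by Urschel of a proof of \eqref{conj}, together with an inverse quasi-polynomial lower bound. We have not been able to consult or verify it, and we claim no priority for these two qualitative statements.

In this paper we find the actual rate of decay. The tail is of log-normal type, and its leading constant is $1/(2\ln2)$. To our knowledge, neither the upper nor the lower bound was known with this constant.

The guiding idea comes from the work of Lamb, Olic\'on-M\'endez and Rasmussen \cite{LOR} on random maps with bounded noise. Such a system cannot approach the boundary of its support faster than a deterministic \emph{extremal map}. If that map contracts by a factor $\lambda_0$, then getting within distance $\varepsilon$ of the boundary takes at least $\ln\varepsilon/\ln\lambda_0$ steps. At each of these steps the noise must fall in a small window, and the lengths of the windows form a geometric sequence. For a noise density that is positive at its endpoint, multiplying them gives the tail
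\begin{equation}\label{LOR}
\exp\Big((1+o(1))\frac{\ln^2\varepsilon}{2\ln\lambda_0}\Big).
\end{equation}
In elimination, the bounded noise is the sequence of multipliers, which pivoting confines to $[-1,1]$. The extremal map halves the reciprocal of the growth, and our result is \eqref{LOR} with $\varepsilon=1/x$ and $\lambda_0=1/2$. The difficulty is that the state is now a matrix. Its other singular values could make the windows wider, while its many multipliers could make them narrower. We show that neither happens at leading order.

\subsection{Example: one finely tuned row}\label{sec:ex}

Let $0<\theta<1$ and $1<\mu<1+\theta$, and suppose that the first $r$ columns of the matrix are
\[
\begin{pmatrix}
2&2\mu^{-1}&\cdots&2\mu^{1-r}\\
1&0&\cdots&0\\
\theta&1&&0\\
\vdots&&\ddots&\\
\theta&\theta&\cdots&1
\end{pmatrix}.
\]
Partial pivoting selects the rows in their natural order, because the multipliers after the first step are $\theta-\mu$ and $\theta(1-\mu)$. After $r$ steps, the first row enters the last one with a coefficient of modulus $\mu^{r-1}/2$. A generic further column is amplified by this factor.

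The lower rows tolerate perturbations of a fixed size. Only the first row needs exponential accuracy, since its $j$th entry must lie in a window of length of order $\mu^{-j}$. These windows have total probability about $\mu^{-r^2/2}$. With $x=\mu^r$ and $\mu$ close to $2$, this is close to $\exp(-\ln^2x/(2\ln2))$ on the logarithmic scale. Prescribing the lower rows entry by entry would cost another factor $e^{-cr^2}$. In Section~\ref{sec:lower} we produce a suitable version of them at a negligible price.

\subsection{Set-up and main results}

Let $A=(a_{ij})$ be an $n\times n$ matrix with independent $N(0,1)$ entries and columns $A_1,\dots,A_n$. We work in exact arithmetic and record the row operations instead of exchanging rows. Put $I_0=\emptyset$ and $v_i^0=e_i$. At step $k$, the pivot row $p_k$ maximises $|\langle v_i^{k-1},A_k\rangle|$ over $i\notin I_{k-1}$, and $u_k$ denotes the maximum. We set $I_k=I_{k-1}\cup\{p_k\}$ and
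\begin{equation}\label{rec}
v_i^k=v_i^{k-1}-l_{ik}v_{p_k}^{k-1},\qquad
l_{ik}=\frac{\langle v_i^{k-1},A_k\rangle}{\langle v_{p_k}^{k-1},A_k\rangle}\in[-1,1],\qquad i\notin I_k.
\end{equation}
Ties and zero pivots have probability zero. The matrix that remains after $k$ steps has entries $\langle v_i^k,A_j\rangle$, so
\[
\rho_n=\frac{\max\{|\langle v_i^k,A_j\rangle|:0\le k<j\le n,\ i\notin I_k\}}{\max_{i,j}|a_{ij}|}.
\]

\begin{thmIntro}[\textbf{Upper bound beyond $\sqrt n$}]\label{A}
There is an absolute constant $C$ such that, for all $n\ge3$ and $x\ge1$,
\[
\PP\Big(\rho_n>x\sqrt n\,e^{C(\ln\ln(nx))^2}\Big)\le2n\exp\Big(-\frac{\ln^2x}{2\ln2}\Big).
\]
\end{thmIntro}

This implies \eqref{conj}. The exponent $1/2$ cannot be lowered, because $u_1\cdots u_n=|\det A|$ is $n^{n/2+o(n)}$ with high probability. The next result shows that the constant $2\ln2$ cannot be improved either.

\begin{thmIntro}[\textbf{Asymptotic scaling of the tail}]\label{B}
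For every $\lambda\in(1,2)$ there is $C_\lambda$ such that, for $n\ge C_\lambda$ and $n\le x\le\lambda^n$,
\begin{equation}\label{lower}
\PP(\rho_n>x)\ge\exp\Big(-\frac{\ln^2x}{2\ln\lambda}-C_\lambda\big(\ln n+(\ln\ln x)^2\big)\ln x\Big).
\end{equation}
If $\ln x_n/\ln n\to\infty$ and $\limsup x_n^{1/n}<2$, then
\begin{equation}\label{limit}
\lim_{n\to\infty}\frac{\ln\PP(\rho_n>x_n)}{\ln^2x_n}=-\frac1{2\ln2}.
\end{equation}
\end{thmIntro}

Thus the tail is much heavier than exponential, and on this scale it does not depend on the dimension. The lower bound is proved by exhibiting a large pivot, so both theorems also hold if growth is measured on the final triangular factor only.

\subsection{Outlook}

At thresholds $x=n^\alpha$ we obtain the order of $\ln\PP(\rho_n>x)$ but not the constant, see Corollary~\ref{cor}. There the price of arranging the multipliers is comparable to that of the windows. We also do not determine the subpolynomial correction to the typical size $\sqrt n$.

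For complex Gaussian matrices the windows become discs, which suggests that the constant in \eqref{limit} doubles. Our control of the small singular values uses that the entries are centred and Gaussian. We do not address other distributions or the smoothed problem of \cite{San}.

\subsection*{Structure of the paper}
Section~\ref{sec:pre} collects one-step estimates and facts on Gaussian matrices. Section~\ref{sec:fund} bounds the product of consecutive pivots. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:tails}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

A \emph{Gaussian} matrix or vector has independent $N(0,1)$ entries. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\mathcal F_k$ for the $\sigma$-algebra generated by $A_1,\dots,A_k$. We use three standard facts, valid for $s\ge0$.
\begin{itemize}
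\item[(G1)] If $\xi$ is Gaussian and $\PP(\xi\in\mathcal A)\ge1/2$, then $\PP(\operatorname{dist}(\xi,\mathcal A)>s)\le e^{-s^2/2}$ \cite{Led}.
\item[(G2)] If $S$ is fixed and $Z$ is Gaussian with $t$ columns, then $\|SZ\|\le\|S\|_F+\|S\|(\sqrt t+s)$ except with probability $e^{-s^2/2}$ \cite[Section 10]{HMT}.
\item[(G3)] If $W$ is $p\times t$ Gaussian with $p\le t-2$, then $\EE\tr(WW^T)^{-1}=p/(t-p-1)$ \cite[Section 10]{HMT}, and $\sigma_{\min}(W)\ge\sqrt t-\sqrt p-s$ except with probability $e^{-s^2/2}$ \cite[Theorem II.13]{DS}.
\end{itemize}

\subsection{Volumes and the cost of a small pivot}

The vector $v_i^k$ is $\mathcal F_k$-measurable. It is the unique vector supported on $I_k\cup\{i\}$ that has $i$th coordinate $1$ and is orthogonal to $A_1,\dots,A_k$. Its restriction to $I_k$ is therefore $-(a_{i1},\dots,a_{ik})B_k^{-1}$, where $B_k=(a_{p_sj})_{s,j\le k}$ is the \emph{pivot block}. Put $X_k=\max_{i\notin I_k}\|v_i^k\|$. By \eqref{rec},
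\begin{equation}\label{double}
X_0=1,\qquad X_k\le2X_{k-1}.
\end{equation}
This is the comparison with the extremal map.

For $J$ disjoint from $I_k$, the vectors $v_i^k$, $i\in J$, are linearly independent. Let $\vol_k(J)$ be the volume of the parallelepiped they generate, and let $P_{k,J}$ be the orthogonal projection onto their span. Define
\[
m_\ell^k=\max_{|J|=\ell}\ln\vol_k(J)\quad(0\le\ell\le n-k),\qquad
c_k=\max_{0\le\ell\le n-k+1}\big(m_\ell^{k-1}-\ell\ln u_k\big).
\]
Then $m_0^k=m_\ell^0=0$, $m_1^k=\ln X_k$ and $c_k\ge0$. We call $c_k$ the \emph{cost} of step $k$.

\begin{prop}\label{step}
\begin{itemize}
\item[(a)] If $J\cap I_k=\emptyset$ and $J'=J\cup\{p_k\}$, then $u_k\vol_k(J)=\|P_{k-1,J'}A_k\|\vol_{k-1}(J')$.
\item[(b)] For $s\ge0$, $\PP(c_k>s\mid\mathcal F_{k-1})\le e^{-s}$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Write $P=P_{k-1,J'}$. Row operations preserve volume, so $\vol_{k-1}(J')$ equals $\vol_k(J)$ times the distance from $v_{p_k}^{k-1}$ to the span of the $v_i^k$, $i\in J$. This span is the hyperplane orthogonal to $PA_k$ in the range of $P$. Hence the distance is $u_k/\|PA_k\|$.

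(b) We have $c_k>s$ exactly when $u_k<\tau:=\max_{\ell\ge1}\exp((m_\ell^{k-1}-s)/\ell)$. Choose $\ell$ attaining this maximum and $J$ attaining $m_\ell^{k-1}$. Both are $\mathcal F_{k-1}$-measurable. The conditional density of $(\langle v_i^{k-1},A_k\rangle)_{i\in J}$ is at most $(2\pi)^{-\ell/2}e^{-m_\ell^{k-1}}$. So this vector lies in $[-\tau,\tau]^\ell$ with probability at most $\tau^\ell e^{-m_\ell^{k-1}}=e^{-s}$.
\end{proof}

\subsection{Small eigenvalues under Gaussian updates}

Call a positive semidefinite matrix \emph{$(d,\Lambda,w)$-regular} if, after discarding at most $d$ eigenvalues, the remaining eigenvalues $h$ are positive and satisfy
\[
\sum h^{-1}\le\Lambda,\qquad \max h^{-1}\le\Lambda/w.
\]
This property is preserved when the matrix increases. In a direct sum with common $w$, the parameters $d$ and $\Lambda$ add. By interlacing, if a principal submatrix of codimension $d'$ is $(d,\Lambda,w)$-regular, then the matrix is $(d+d',\Lambda,w)$-regular.

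\begin{lemma}\label{reg}
Let $t,g\ge1$ be integers, let $T\ge t$, and put $C_0=2200$.
\begin{itemize}
\item[(a)] If $W$ is $p\times t$ Gaussian, then except with probability $e^{-T}$ the matrix $WW^T$ is
\[
\big((p-t+g)_++128Tt/g^2,\ 64t/g,\ g\big)\text{-regular}.
\]
\item[(b)] Let $H$ be $(d,\Lambda,t)$-regular with $\Lambda\ge1$, let $Z$ be Gaussian with $t$ columns, and let $g\le t$. Except with probability $2e^{-T}$, the matrix $H+ZZ^T$ is
\[
\big((d-t+g)_++128Tt/g^2,\ C_0T\Lambda/g,\ g\big)\text{-regular}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) The claim is void if $g>t$. Otherwise, deleting rows, we may assume $p\le t-g$. We may also assume $g\ge8\sqrt t$, since otherwise all eigenvalues can be discarded. Let $\mathcal A$ be the set of matrices $W'$ with
\[
\sigma_{\min}(W')\ge g/(4\sqrt t),\qquad \sum_i\sigma_i(W')^{-2}\le8t/g.
\]
By (G3) and Markov's inequality, $\PP(W\in\mathcal A)\ge1/2$. By (G1), except with probability $e^{-T}$ there is $W'\in\mathcal A$ with $\|W-W'\|_F^2\le2T$. Mirsky's inequality \cite{Mir} gives $\sum_i(\sigma_i(W)-\sigma_i(W'))^2\le2T$. Hence at most $128Tt/g^2$ indices satisfy $\sigma_i(W)<\sigma_i(W')/2$, and we discard these.

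(b) After a rotation, $H\ge0\oplus H_1$, where the zero block has size at most $d$, $\tr H_1^{-1}\le\Lambda$ and $\|H_1^{-1}\|\le\Lambda/t$. Split $Z$ accordingly into an upper part $W$ and a lower part $Z_1$. By (G2), $\beta:=\|H_1^{-1/2}Z_1\|\le4\sqrt{\Lambda T/t}$ except with probability $e^{-T}$. For $y=(y_0,y_1)$,
\[
\|W^Ty_0\|^2\le\big(\|Z^Ty\|+\beta\|H_1^{1/2}y_1\|\big)^2\le(1+\beta^2)\,y^T(H+ZZ^T)y.
\]
Since also $y_1^TH_1y_1\le y^T(H+ZZ^T)y$, we obtain
\[
2(H+ZZ^T)\ge\frac{t}{17\Lambda T}\,WW^T\oplus H_1.
\]
Now apply (a) to $W$.
\end{proof}

\section{A fundamental lemma}\label{sec:fund}

In this section $n$ exceeds a large absolute constant and $L\ge10\ln n$ is an integer. Put
\[
q=3L^3,\qquad\kappa=L^3,\qquad D=\sqrt n\,e^{10\ln^2L},\qquad D_1=\sqrt n\,e^{20\ln^2L}.
\]
Let $\mathcal G$ be the event that the following conditions hold:
\begin{itemize}
\item[C1:] $m_{q+1}^k\le m_q^k+\ln D$ whenever $q+1\le n-k$;
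\item[C2:] $\|P_{k,J}A_j\|\le\kappa$ whenever $j>k$, $J\cap I_k=\emptyset$ and $|J|\le q+1$;
\item[C3:] $c_k\le L^3$ for all $k$.
\end{itemize}
The next lemma says that a run of consecutive pivots has geometric mean at most $n^{1/2+o(1)}$, up to a heavily discounted share of the earlier costs.

\begin{lemma}\label{fund}
We have $\PP(\mathcal G)\ge1-e^{-L^2}$. On $\mathcal G$, for all $k\le n-1$ and $1\le t\le\min\{k,q\}$,
\begin{equation}\label{pivots}
\sum_{j=0}^{t-1}\ln u_{k-j}\le t\ln D_1+\sum_{j=t}^{k-1}\frac{t}{j(j+1)}\,c_{k-j}.
\end{equation}
\end{lemma}

For C1 we need to know that the pivot block has few very small singular values. Controlling these on a sequence of scales is the strategy of \cite{HT}. The version below loses only a power of $L$ on each of $O(\ln\ln n)$ scales. Write $B_{N,k}$ for the pivot block obtained from an $N\times k$ Gaussian matrix.

\begin{prop}\label{edge}
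For $k\le N\le n$, except with probability $e^{-6L^4}$, we have $B_{N,k}^{-1}=R+E$ with $\operatorname{rank}R\le q$ and $\|E\|_F^2\le nL^{-3}e^{15\ln^2L}$. Here $R$ is a truncated singular value decomposition of $B_{N,k}^{-1}$.
\end{prop}
\begin{proof}
\emph{Step 1: removing the last pivots.} For $t\le k$ and measurable $f\ge0$,
\begin{equation}\label{delete}
\EE f(B_{N,k})\le N^t\,\EE f\big([\,Y\ \ Z\,]\big),\qquad Y=\begin{pmatrix}B_{N-t,k-t}\\ G\end{pmatrix},
\end{equation}
where $G$ is $t\times(k-t)$ Gaussian, $Z$ is $k\times t$ Gaussian, and the three blocks are independent. To see this, sum over the at most $N^t$ values of $(p_{k-t+1},\dots,p_k)$. Deleting these rows does not change the first $k-t$ pivots. The pivots of the reduced matrix are independent of the deleted rows and of the last $t$ columns. Dropping the requirement that the deleted rows be the next pivots gives \eqref{delete}.

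\smallskip\noindent\emph{Step 2: induction on scales.} Put $g_0=L^3$ and $g_{s+1}=\lceil g_s^{5/4}\rceil$. Let $s_*$ be the first index with $g_{s_*}\ge n$, so that $s_*\le5\ln L$, and put $\Gamma_s=L^{3(s_*-s)}$. We show by downward induction on $s$ that, for all $k\le N\le n$, the matrix $B_{N,k}^TB_{N,k}$ is
\begin{equation}\label{claim}
(3g_s,\ \Gamma_sn/g_s,\ g_s)\text{-regular, except with probability }e^{-6Lg_s}.
\end{equation}
The case $s=0$ is the proposition, and the case $s=s_*$ is void.

Assume \eqref{claim} for $s+1$. Put $g=g_s$, $t=6g_{s+1}$ and $T=Lt$. Since $g\ge L^3$ and $L$ is large,
\[
512L\le g,\qquad 128Tt/g^2\le5120L\sqrt g\le g.
\]
If $k\le t$, apply \eqref{delete} with $k$ in place of $t$, and Lemma~\ref{reg}(a) to the resulting $k\times k$ Gaussian matrix. This gives $(2g,64n/g,g)$-regularity except with probability $n^te^{-T}$.

If $k>t$, put $\Lambda=36\Gamma_{s+1}n/t\ge1$ and $B=B_{N-t,k-t}$. By the induction hypothesis, $B^TB$ is $(t/2,\Lambda,t)$-regular except with probability $e^{-T}$. Lemma~\ref{reg}(b), with $t/2$ in the role of $g$, shows that $Y^TY=B^TB+G^TG$ is $(512L,4C_0L\Lambda,t)$-regular. The matrix $YY^T$ has the same eigenvalues and $t$ further zeros, so it is $(t+512L,4C_0L\Lambda,t)$-regular. A second application of Lemma~\ref{reg}(b) shows that $YY^T+ZZ^T$ is $(3g,\Lambda',g)$-regular, where
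\[
\Lambda'=4C_0^2L^2t\Lambda/g=144C_0^2L^2\Gamma_{s+1}n/g\le\Gamma_sn/g.
\]
The exceptional probabilities add up to $5e^{-T}$.

In both cases \eqref{claim} fails with probability at most $5n^te^{-T}\le5e^{-9T/10}\le e^{-6Lg}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{fund}]
\emph{Part 1: the probability of $\mathcal G$.} Fix $k\le n-1$ and a row $i$. On the event $i\notin I_k$, the block $B_k$ is the pivot block of the matrix without row $i$, which is independent of that row. Decompose its inverse as in Proposition~\ref{edge}, and apply (G2) with $s=\sqrt{2L^3}$ to $(a_{i1},\dots,a_{ik})E$. Now take a union bound over $i$ and $k$. Except with probability $2n^2e^{-L^3}$, all the vectors $v_i^k$ with a given $k$ lie within distance
\[
D_0=3\sqrt n\,e^{8\ln^2L}
\]
of one subspace of dimension at most $q$, namely the row space of $R$ placed in the coordinates $I_k$.

Given $q+1$ of these vectors, some combination $\sum z_iv_i^k$ with $\|z\|=1$ is orthogonal to this subspace. It has norm at most $\sqrt{q+1}\,D_0$. The vector with the largest $|z_i|$ is then within distance $(q+1)D_0\le D$ of the span of the others. This gives C1.

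Condition C2 concerns at most $n^{q+3}\le e^{L^4}$ triples $(k,j,J)$. By (G2), each fails with probability at most $e^{-L^6/8}$. Condition C3 fails with probability at most $ne^{-L^3}$ by Proposition~\ref{step}(b). The total is less than $e^{-L^2}$.

\smallskip\noindent\emph{Part 2: the bound on the pivots.} We use a recursion modelled on Wilkinson's analysis of complete pivoting \cite{Wil}. On $\mathcal G$, Proposition~\ref{step}(a) and C2 give
\begin{equation}\label{one}
m_\ell^k+\ln u_k\le m_{\ell+1}^{k-1}+\ln\kappa,\qquad k\ge1,\quad0\le\ell\le\min\{q,n-k\}.
\end{equation}
By the definition of the cost, $\ln u_k\ge(m_{\ell+1}^{k-1}-c_k)/(\ell+1)$. Hence, for $\ell\ge1$,
\begin{equation}\label{wilk}
\frac{m_\ell^k}{\ell}\le\frac{m_{\ell+1}^{k-1}}{\ell+1}+\frac{c_k}{\ell(\ell+1)}+\frac{\ln\kappa}{\ell}.
\end{equation}
For $\ell=q$, conditions C1 and C3 turn this into
\[
m_q^k\le\frac q{q+1}\big(m_q^{k-1}+\ln D+1\big)+\ln\kappa.
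\]
Since $m_q^0=0$, induction gives $m_q^k/q\le\ln D+1+2\ln\kappa$ for all $k\le n-q$.

Now start from $m_t^{k-t}$ and iterate \eqref{wilk} until the lower index reaches $q$ or the upper index reaches $0$. We obtain
\[
\frac{m_t^{k-t}}t\le\ln D+1+(3+\ln q)\ln\kappa+\sum_{j=t}^{k-1}\frac{c_{k-j}}{j(j+1)}.
\]
Finally, summing \eqref{one} over the pairs $(\ell,k)=(j,k-j)$, $0\le j<t$, gives
\[
\sum_{j=0}^{t-1}\ln u_{k-j}\le m_t^{k-t}+t\ln\kappa.
\]
As $\ln D+1+(4+\ln q)\ln\kappa\le\ln D_1$, the bound \eqref{pivots} follows.
\end{proof}

\section{Tails of the growth factor}\label{sec:tails}

\subsection{The upper bound}

We go back in time by the hitting time of the extremal map, as in \cite{LOR}. Throughout this period $X$ is large by \eqref{double}, whereas the pivots are not large by Lemma~\ref{fund}. The difference has to be paid in costs.

\begin{proof}[Proof of Theorem~\ref{A}]
Since $\rho_n\le2^{n-1}$, we may assume that $n$ is large and $x\le2^n$. Put
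\[
L=\lceil10\ln(nx)\rceil,\qquad t=\lceil\log_2x\rceil+1\le L.
\]
Suppose that $\mathcal G$ holds and that $X_k>2^tL^6D_1$ for a given $k\le n-1$. Then $k>t$ by \eqref{double}. For $0\le j<t$, the definition of the cost and \eqref{double} give
\[
c_{k-j}\ge\ln X_{k-j-1}-\ln u_{k-j}\ge\ln X_k-(j+1)\ln2-\ln u_{k-j}.
\]
Summing and using \eqref{pivots}, we find
\begin{equation}\label{costs}
\sum_{j=0}^{k-1}w_jc_{k-j}\ge\frac{t(t-1)}2\ln2+6t\ln L,
\end{equation}
where $w_j=1$ for $j<t$ and $w_j=t/(j(j+1))$ for $j\ge t$. These weights lie in $[0,1]$ and sum to at most $t+1$.

Let $\vartheta=1-1/L$. By Proposition~\ref{step}(b) and convexity,
\[
\EE\big[e^{\vartheta w_jc_{k-j}}\mid\mathcal F_{k-j-1}\big]\le(1-\vartheta w_j)^{-1}\le L^{w_j}.
\]
Using $t\le L$, we see that \eqref{costs} has probability at most
\[
L^{t+1}\exp\Big(-\frac{t(t-1)}2\ln2+t-3t\ln L\Big)\le\exp\Big(-\frac{\ln^2x}{2\ln2}\Big).
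\]
We sum this bound over $k$. On $\mathcal G$, condition C2 gives $|\langle v_i^k,A_j\rangle|\le\kappa X_k$. Moreover, $\max|a_{ij}|\ge1/10$ except with probability $e^{-2n^2}$. Therefore
\[
\PP\big(\rho_n>40x\kappa L^6D_1\big)\le n\exp\Big(-\frac{\ln^2x}{2\ln2}\Big)+e^{-L^2}+e^{-2n^2}.
\]
Each of the last two terms is at most $\exp(-\ln^2x/(2\ln2))$, and $40\kappa L^6D_1\le\sqrt n\,e^{C(\ln\ln(nx))^2}$. The theorem follows.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

Fix $\lambda\in(1,2)$. Choose $\delta\in(0,1/10)$ and an integer $b\ge2$ such that
\[
\nu:=\Big(\tfrac12(2-3\delta)^{b-1}\Big)^{1/b}>\max\{\lambda,3/2\},
\]
and put $\theta=1-\delta$ and $\eta=\delta/10$. From now on, constants may depend on $\lambda$, $\delta$ and $b$.

Number the rows of $A$ from $0$ to $n-1$, and let $r\le n-1$ be a multiple of $b$. Let $S$ be the submatrix formed by the rows $1,\dots,n-1$ and the first $r$ columns, and denote its rows by $s_i$. Write $S=\sL\sU$ for its factorisation \emph{without} pivoting. Thus $\sL$ is unit lower trapezoidal and $\sU$ is $r\times r$ upper triangular.

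Let $\Theta$ be the $b\times b$ unit lower triangular matrix with all entries below the diagonal equal to $\theta$. Let $\sL^*$ be the $(n-1)\times r$ matrix with $r/b$ diagonal blocks $\Theta$ and zeros elsewhere. This is a blockwise version of the lower rows in Section~\ref{sec:ex}.

\begin{lemma}[\textbf{Price of the pattern}]\label{pattern}
There is a constant $C_*$ such that the following holds for $r\ge C_*$ and $K=C_*(\sqrt{\ln n}+\ln r)$. Let $\mathcal E$ be the event that
\[
\max_{i,j}|\sL_{ij}-\sL^*_{ij}|\le\eta,\qquad\min_j|\sU_{jj}|\ge1,\qquad\max_{i\le r}\|s_i\|\le2\sqrt r+bK.
\]
Then $\PP(\mathcal E)\ge\frac14e^{-bK^2r}$.
\end{lemma}
\begin{proof}
\emph{Step 1: a change of measure.} Let $k$ range over $0,b,\dots,r-b$. Let $Q_k$ be the $r\times(r-k)$ matrix whose columns form an orthonormal basis of $\{s_1,\dots,s_k\}^\perp$ in \emph{staircase form}. This means that column $j$ is supported on the first $k+j$ coordinates and has positive coordinate $k+j$. Almost surely, $Q_k$ exists and is unique. Let $F_k$ consist of its first $b$ columns.

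Define a law $\mathbb Q$ for $S$ inductively. The block of rows $k+1,\dots,k+b$ is
\[
S_k=G_k+K\Theta F_k^T,
\]
where the $G_k$ are independent $b\times r$ Gaussian matrices. The rows beyond $r$ are independent Gaussian vectors. By the chain rule, the relative entropy of $\mathbb Q$ with respect to $\PP$ is
\[
\mathcal H=\tfrac12K^2\|\Theta\|_F^2\,r/b\le\tfrac12bK^2r.
\]
The entropy inequality gives $\mathbb Q(\mathcal E)\ln(1/\PP(\mathcal E))\le\mathcal H+\ln2$. So it suffices to prove $\mathbb Q(\mathcal E)\ge1/2$. Below we work under $\mathbb Q$, and implied constants do not depend on $C_*$ once it is large.

\smallskip\noindent\emph{Step 2: the $F_k$ are almost orthogonal.} Since $Q_k$ depends only on earlier blocks, the matrices $G_kQ_k$ are independent and Gaussian. Hence the matrices
\[
\Xi_k:=S_kQ_k=[\,K\Theta+N_k\ \ \gamma_{k,1}\ \cdots\ \gamma_{k,r-k-b}\,]
\]
are independent, with $N_k$ and $\gamma_{k,j}$ Gaussian. We have $Q_{k+b}=Q_kO_k$, where $O_k$ is the orthonormal basis of $\ker\Xi_k$ in staircase form. In particular, $O_k$ depends on $\Xi_k$ only.

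Let $o_j\in\RR^b$ consist of the first $b$ entries of column $j$ of $O_k$. We record two properties.

First, changing the sign of $\gamma_{k,j}$ reflects $\ker\Xi_k$ in coordinate $b+j$. By uniqueness of the staircase basis, it changes the sign of $o_j$ and leaves the other $o_i$ unchanged.

Second, column $j$ of $O_k$ is the normalisation of the shortest vector of $\ker\Xi_k$ that is supported on the first $b+j$ coordinates and has coordinate $b+j$ equal to $1$. Comparing with the competitor $(-(K\Theta+N_k)^{-1}\gamma_{k,j},\,e_j)$ gives
\[
\|o_j\|\le\|(K\Theta+N_k)^{-1}\gamma_{k,j}\|.
\]
With probability $1-O(r^{-2})$, all entries of all the $G_kQ_k$ have modulus at most $3\sqrt{\ln r}$. In that case $\|o_j\|=O(\sqrt{\ln r}/K)$ for all $k$ and $j$.

Let $f$ be a column of $F_{k'}$ with $k'>k$. Then $f=Q_kO_kz$, where the unit vector $z$ depends only on $\Xi_{k+b},\dots,\Xi_{k'-b}$. Thus
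\[
F_k^Tf=\sum_jz_jo_j.
\]
Multiplying the $\gamma_{k,j}$ by independent random signs preserves the joint law of the $\Xi$'s. So, by Hoeffding's inequality, each entry of this sum is at most $3\sqrt{\ln r}\max_j\|o_j\|$ in modulus, except with probability $2r^{-9/2}$. By a union bound, with probability $1-O(r^{-2})$ all entries of all the matrices $F_k^TF_{k'}$, $k<k'$, are $O(\ln r/K)$.

\smallskip\noindent\emph{Step 3: the factorisation.} The matrix $F=[F_0\ F_b\ \cdots\ F_{r-b}]$ is upper triangular with diagonal entries in $(0,1]$. The first $k$ rows of $SF_k$ vanish. For $i>k$, the unshifted part of $s_i$ is independent of $F_k$, so its inner product with a column of $F_k$ is standard normal. With probability $1-O(n^{-2})$, all these inner products have modulus at most $3\sqrt{\ln n}$.

Together with Step 2, this shows that $SF/K$ is block lower triangular and that all entries of $SF/K-\sL^*$ are $O(1/C_*)$. Its diagonal blocks therefore have triangular factorisations $\sL_k\sU_k$ with $\sL_k=\Theta+O(1/C_*)$ and $\sU_k=I+O(1/C_*)$. Let $V$ be the block diagonal matrix formed by the $\sU_k$. Then
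\[
\sL=K^{-1}SFV^{-1},\qquad\sU=KVF^{-1}.
\]
For large $C_*$, the first two conditions in $\mathcal E$ follow. The third holds with probability at least $1-re^{-r/4}$ by (G2). Hence $\mathbb Q(\mathcal E)\ge1/2$.
\end{proof}

It remains to place row $0$ in a geometric sequence of windows.

\begin{proof}[Proof of Theorem~\ref{B}]
\emph{Part 1: the lower bound \eqref{lower}.} Put $\tau_1=2$ and $\tau_{j+1}=\tau_j/\lambda_j$, where $\lambda_j=1/2$ if $b$ divides $j$ and $\lambda_j=2-3\delta$ otherwise. Then
\[
C_1^{-1}\nu^{-j}\le\tau_j\le C_1\nu^{-j}
\]
for a constant $C_1$. Let $r$ be the least multiple of $b$ with $\nu^r>2C_1n^2x$. For large $n$ we have $C_*\le r\le n-1$, because $n\le x\le\lambda^n$ and $\nu>\lambda$. Moreover, $r\le\ln x/\ln\nu+O(\ln n)=O(\ln x)$.

Write the first $r$ entries of row $0$ as $s_0=y\sU$, where $y$ is a row vector. Let $\mathcal E'$ be the event that $|y_j/\tau_j-1|\le\eta$ for all $j\le r$.

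\smallskip\noindent\emph{Claim 1: on $\mathcal E\cap\mathcal E'$, the first $r$ pivot rows are $0,\dots,r-1$, and $X_r>n^2x$.}

Multiplying the first $r$ columns by $\sU^{-1}$ changes neither the pivot rows nor the vectors $v_i^k$. So we may replace them by the columns $Y_j=(y_j,\sL_{1j},\dots,\sL_{n-1,j})^T$. All entries of $\sL$ have modulus at most $1$, and $y_1>1$. Hence row $0$ is the first pivot row.

Suppose that the first $j$ pivot rows are $0,\dots,j-1$, where $1\le j<r$. The column examined at the next step is proportional to
\[
Y_j-\mu_jY_{j+1},\qquad\mu_j=y_j/y_{j+1},
\]
since this combination vanishes on those rows. Its entry in row $j$ is $1$, and $|\mu_j-\lambda_j|\le\delta$. Its entry in a row $i>j$ is $\sL_{ij}-\mu_j\sL_{i,j+1}$, whose modulus is at most
\begin{itemize}
\item $\eta+1/2+\delta$, if $b$ divides $j$;
\item $(2-2\delta)-\theta+\eta$, if $b$ does not divide $j$ and $i=j+1$;
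\item $\theta(1-2\delta)+3\eta$, if $b$ does not divide $j$ and $i>j+1$.
\end{itemize}
All three numbers are less than $1$, so the next pivot row is $j$.

Let $\sL'$ be the top $r\times r$ block of $\sL$. The vector $(-1,\,y\sL'^{-1})$, indexed by the rows $0,\dots,r$, is orthogonal to the first $r$ columns. Its last coordinate is $y_r$. It therefore equals $y_rv_r^r$, and $X_r\ge1/y_r>n^2x$.

\smallskip\noindent\emph{Claim 2: on $\mathcal E$, we have $\PP(\mathcal E'\mid S)\ge\nu^{-r^2/2}e^{-O(r+K^2)}$.}

The entries of $\Theta^{-1}$ below the diagonal are $-\theta(1-\theta)^{i-j-1}$, so its rows have $\ell^1$ norm at most $2$. Let $\sL''$ be the top $r\times r$ block of $\sL^*$. Then $\sL''^{-1}\sL'$ is unit lower triangular with off-diagonal entries of modulus at most $2\eta$. Consequently, row $j$ of $\sL'^{-1}$ has $\ell^1$ norm at most $2(1+2\eta)^{j-1}$.

Since $1+2\eta<\nu$, on $\mathcal E'$ the vector $y\sL'^{-1}$ has bounded $\ell^1$ norm. Its entries are the coefficients of $s_0$ as a combination of $s_1,\dots,s_r$. Hence $\|s_0\|^2=O(r+K^2)$, and the Gaussian density of $s_0$ is at least $e^{-O(r+K^2)}$ on the set defined by $\mathcal E'$. That set is a parallelepiped of volume
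\[
|\det\sU|\prod_{j=1}^r2\eta\tau_j\ge\nu^{-r^2/2}e^{-O(r)}.
\]
This proves the claim.

\smallskip
The column $A_{r+1}$ is independent of $\mathcal F_r$, so $\PP(u_{r+1}\ge X_r\mid\mathcal F_r)\ge1/4$. Combining Lemma~\ref{pattern} with the two claims, we get
\[
\PP(u_{r+1}>n^2x)\ge\exp\Big(-\frac{r^2}2\ln\nu-O\big(r\ln n+r\ln^2r\big)\Big).
\]
The right-hand side is at least $e^{-O(n^2)}$. In comparison, $\PP(\max|a_{ij}|>n^2)\le n^2e^{-n^4/2}$ is negligible. Inserting the bounds on $r$ and using $\nu>\lambda$ gives \eqref{lower}.

\smallskip\noindent\emph{Part 2: the limit \eqref{limit}.} Under the assumptions on $x_n$, the bound \eqref{lower} applies for every $\lambda$ close to $2$, and its error term is $o(\ln^2x_n)$. Letting $\lambda\to2$ gives the lower limit. For the upper limit, apply Theorem~\ref{A} with
\[
x=x_nn^{-1/2}e^{-C(\ln\ln(nx_n))^2}=x_n^{1-o(1)}.\qedhere
\]
\end{proof}

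We end with the consequences on the polynomial and exponential scales.

\begin{coro}\label{cor}
For every $\alpha>1/2$,
\[
-\infty<\liminf_{n\to\infty}\frac{\ln\PP(\rho_n>n^\alpha)}{\ln^2n}\le\limsup_{n\to\infty}\frac{\ln\PP(\rho_n>n^\alpha)}{\ln^2n}\le-\frac{(\alpha-1/2)^2}{2\ln2}.
\]
For every $\beta\in(1,2)$,
\[
\lim_{n\to\infty}\frac{\ln\PP(\rho_n>\beta^n)}{n^2}=-\frac{\ln^2\beta}{2\ln2}.
\]
\end{coro}
\begin{proof}
For the first statement, use \eqref{lower} with $x=n^{\max\{\alpha,1\}}$, and Theorem~\ref{A} with $x=n^{\alpha-1/2-o(1)}$. The second is \eqref{limit} with $x_n=\beta^n$.
\end{proof}

\end{document}
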